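\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\Ot}{\tilde O}
\newcommand{\Vor}{\mathrm{Vor}}
\newcommand{\face}{\mathrm{face}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{Dynamic Exact Nearest Neighbors in Planar Graphs\\ in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We preprocess a directed planar graph in $n^{1+o(1)}$ time and space so that a set of additively weighted sites, placed at arbitrary vertices, can be maintained under insertions, deletions and exact nearest-site queries in polylogarithmic time per operation. The previous best bound for exact answers was $\Ot(\sqrt n)$, and polylogarithmic time was known only for approximate answers. The main ingredient is an algorithm that builds the Voronoi diagram of any $k$ sites, with a point location structure, in $\Ot(k)$ time.

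As consequences, we obtain an exact vertex-labeled distance oracle that supports label changes in polylogarithmic time, and an exact distance oracle that accepts $k$ arbitrary additional arcs with the query and answers in $\Ot(k)$ time.
\end{abstract}

\section{Introduction}

Nearest neighbor search is one of the basic problems in data structures. In its graph version a weighted graph is fixed, some of its vertices hold {\em sites}, and a query asks for the site closest to a given vertex. Often the sites come and go while the graph stays the same, as with the available vehicles in a road network. We then want a structure that is quick both to query and to update. A closely related structure is the {\em vertex-labeled distance oracle}~\cite{HLWY}, which keeps one set of sites for each label.

\paragraph{Nearest neighbors in planar graphs.}
For points in the Euclidean plane, Chan~\cite{Chan10} showed that insertions, deletions and exact queries can all be supported in polylogarithmic time. Kaplan et al.~\cite{KMRSS} extended this to additive weights and other distance functions. For planar graphs, such bounds are known if a $(1+\epsilon)$-approximate answer suffices; see \L\k{a}cki et al.~\cite{LOPSZ} and Laish and Mozes~\cite{LM}. In this paper we consider exact answers.

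\paragraph{Exact nearest neighbors.}
Eppstein, Goodrich and Mamano~\cite{EGM} keep a priority queue of sites at every vertex of a separator hierarchy. This gives $\Ot(\sqrt n)$ time per operation with $\Ot(n^{1.5})$ space. Much more is known about the distance between two vertices. Building on Cabello~\cite{Cabello} and Cohen-Addad et al.~\cite{CDW}, Gawrychowski, Mozes, Weimann and Wulff-Nilsen~\cite{GMWW} gave a simple point location structure for Voronoi diagrams whose sites lie on one face. It led to exact distance oracles with $n^{1+o(1)}$ space and polylogarithmic query time~\cite{JACM}. The diagrams needed by these oracles can now be computed quickly~\cite{BGMPW,MP}, and Mozes and Prigan~\cite{MP} construct the whole oracle in $n^{1+o(1)}$ time. Evald, Fredslund-Hansen and Wulff-Nilsen~\cite{EFW} obtained comparable space and query time for nearest-site queries when the graph is undirected and the sites never change. To our knowledge, no exact structure supported both updates and queries in $O(n^{1/2-\epsilon})$ time, even with the full distance matrix at its disposal.

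\paragraph{Our results and techniques.}
A site $s$ has a position $p(s)\in V$ and a weight $\omega(s)$. Its {\em value} at a vertex $v$ is $\omega(s)+d(p(s),v)$. We say that $s$ {\em beats} $s'$ at $v$ if it has the smaller value there, with ties broken by a fixed order on the sites. The {\em nearest} site is the one that beats all the others.

\begin{theorem}\label{thm:main}
A directed planar graph with $n$ vertices and non-negative integer arc lengths can be preprocessed in $n^{1+o(1)}$ time and space so that any number of sets of sites can be maintained as follows. A set $S$ occupies $\Ot(|S|)$ space. Inserting or deleting a site takes amortized polylogarithmic time, and finding the nearest site of $S$ at a given vertex takes polylogarithmic time. The structure is randomized, and the answers and bounds hold with high probability, also against an adaptive adversary.
\end{theorem}

We make no attempt to optimize the logarithmic factors. The dynamic part of the proof is Chan's scheme~\cite{Chan10,Chan20}. It needs two static structures that can be built in time near-linear in the number of sites, which may be far smaller than $n$. Let $\Top_k(S,v)$ be the $k$ best sites of $S$ at $v$, or all of $S$ if $|S|<k$. A {\em $k$-cover} of $S$ is a family of subsets of $S$, called {\em lists}, such that for every vertex $v$ some list contains $\Top_k(S,v)$. Our technical contribution is the following.

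\begin{theorem}\label{thm:static}
After $n^{1+o(1)}$-time preprocessing of the graph, each of the following can be computed for any set $S$ of sites in $\Ot(|S|)$ time, with high probability:
\begin{enumerate}
\item[(a)] a structure that finds the nearest site of $S$ at a given vertex in $\Ot(1)$ time;
\item[(b)] for a given $k$, a $k$-cover of $S$ whose lists have size $\Ot(k)$ each and $\Ot(|S|)$ in total.
\end{enumerate}
\end{theorem}

Our starting point is the idea of~\cite{GMWW}. When the sites lie on one face, the dual of their Voronoi diagram is a ternary tree. This tree can be searched by centroid decomposition, with each step decided by positions in the traversal of a shortest path tree. For arbitrary sites the dual has cycles. We restore the tree by linking the shortest path trees of the cells into one spanning tree, so that the diagram lies in the dual spanning tree and its vertices are branching nodes of that tree.

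The difficulty is to find these nodes without looking at the graph. Earlier algorithms for locating Voronoi vertices~\cite{GKMSW,BGMPW} work with sites on a face, whose shortest path trees can be stored. We need the tree rooted at an arbitrary vertex. So we run the centroid search with a {\em hidden} target, about which we can only ask on which side of an edge it lies. We show that such questions about one shortest path tree can be answered by two such questions about another. This lets the search pass through a hierarchy of small stored diagrams, for pieces of the graph and for their complements as in~\cite{JACM}. The distance oracle is used only as a black box.

\paragraph{Roadmap.}
Section~\ref{sec:dynamic} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:static}. Section~\ref{sec:voronoi} proves Theorem~\ref{thm:static}, assuming the search procedure (Lemma~\ref{lem:search}). Section~\ref{sec:apps} gives applications, and Section~\ref{sec:search} supplies the search procedure. One proof is deferred to the appendix.

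\section{Preliminaries}\label{sec:prelims}

Lengths and weights are non-negative integers that fit in $O(1)$ machine words. The numbers of sites and operations are polynomial in $n$, and $\Ot(\cdot)$ hides factors polylogarithmic in $n$.

We assume that $G$ is a simple plane triangulation of maximum degree at most $9$, and that every edge can be traversed in both directions, possibly at different costs. To arrange this, triangulate the graph, replace each vertex by a cycle of length zero, and triangulate each face again by a zigzag path. All added arcs outside the cycles get a length larger than any finite value of interest.

We make shortest paths unique by a random low-order perturbation~\cite{MVV}. The perturbation only chooses among shortest paths; values of sites refer to the original lengths. Let $T_y$ be the shortest path tree rooted at $y$. Whether $z$ is an ancestor of $v$ in $T_y$ can be read off three perturbed distances. Distances are provided by the following result.

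\begin{theorem}[Mozes and Prigan~\cite{MP}]\label{thm:oracle}
A weighted directed planar graph can be preprocessed in $n^{1+o(1)}$ time and space so that the distance between any two vertices is returned in $\log^{2+o(1)}n$ time.
\end{theorem}

\paragraph{Tours.}
Each edge consists of two {\em darts}, $\alpha$ and its reverse $\bar\alpha$. We write $\face(\alpha)$ for the face to the left of $\alpha$, and call $\alpha$ a dart of that face. The {\em tour} of a tree $U\subseteq G$ is the cyclic order in which a walk around $U$ meets the darts with tail in $U$. Formally, if $uv$ is an edge of $U$, the successor of $uv$ is the dart following $vu$ clockwise around $v$. Otherwise it is the dart following $uv$ clockwise around $u$. We use two standard facts.
\begin{enumerate}
\item[(T1)] If $T$ is a spanning tree, the duals of the other edges form a tree $T^*$ on the faces, of maximum degree $3$. The successor of $\alpha$ belongs to $\face(\alpha)$ if $\alpha$ is in $T$, and to $\face(\bar\alpha)$ otherwise. Thus the tour traces an Euler tour of $T^*$. For a non-tree dart $\alpha$, the cyclic interval $(\alpha,\bar\alpha]$ consists of the darts of the faces on the same side of this edge in $T^*$ as $\face(\bar\alpha)$.
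\item[(T2)] Let $U$ be a subtree of $T_y$ containing $y$. The tour of $T_y$ is obtained from the tour of $U$ by inserting a {\em block} right after each dart $\alpha$ of $T_y$ that leaves $U$. The block consists of all darts whose tails lie below $\alpha$.
\end{enumerate}
The next lemma, proved in the appendix, gives access to the trees $T_y$ without storing them.

\begin{lemma}\label{lem:paths}
After $n^{1+o(1)}$-time preprocessing, with high probability each of the following takes $\Ot(1)$ time.
\begin{enumerate}
\item[(i)] Given $y$, $v$, and a predicate that holds exactly on a non-empty prefix of the shortest $y$-to-$v$ path, find the dart of the path that leaves this prefix, if there is one. The predicate is evaluated $O(\log n)$ times.
\item[(ii)] Given $y$ and three darts, find their cyclic order in the tour of $T_y$.
\end{enumerate}
\end{lemma}

\paragraph{Voronoi cells.}
The nearest site of $S$ at $v$ is the {\em owner} of $v$, and the {\em cell} $\Vor(s)$ is the set of vertices owned by $s$.

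\begin{lemma}\label{lem:beat}
If $z$ lies on the shortest path from $p(s)$ to $v$, and $s'$ beats $s$ at $z$, then $s'$ beats $s$ at $v$.
\end{lemma}
\begin{proof}
From $z$ to $v$, the value of $s$ grows by exactly $d(z,v)$, and the value of $s'$ grows by at most $d(z,v)$.
\end{proof}

In particular, a non-empty cell $\Vor(s)$ spans a subtree of $T_{p(s)}$ that contains $p(s)$. We identify the cell with this subtree.

\section{The Data Structure}\label{sec:dynamic}

In this section we assume Theorem~\ref{thm:static} and prove Theorem~\ref{thm:main}. The construction is that of Chan~\cite{Chan10,Chan20}, with $k$-covers in place of shallow cuttings. We include the argument because our covers come with no geometry.

\paragraph{Preprocessing a set of sites.}
Given a set $A$ of sites, we build a {\em group} as follows. Let $L=\lceil\log_2|A|\rceil$, $k_i=2^{L-i}$ and $A_0=A$. For $i=0,\dots,L-1$, compute a $k_i$-cover $\LL_i$ of $A_i$. Its total size is $\Ot(|A|)$, so for some $\tau=\Ot(1)$ at most $|A|/(2L)$ sites occur in more than $\tau$ lists. Remove these sites from $A_i$ to obtain $A_{i+1}$, and remove them from the lists of $\LL_i$ too. Give each list a counter, initially zero. Finally, build the structure of Theorem~\ref{thm:static}(a) for $A_L$, and declare the sites of $A_L$ {\em live} in the group.

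Every site now occurs in $\Ot(1)$ lists of the group, and $|A_L|\ge|A|/2$. We repeat the construction on $A\setminus A_L$ until no site remains. This yields, in $\Ot(|A|)$ time, a {\em chain} of $O(\log n)$ groups in which every site of $A$ is live exactly once.

\paragraph{Updates.}
We keep chains in slots $0,1,2,\dots$, managed like a binary counter~\cite{BS}. To insert a site, let $j$ be the first empty slot. Build a chain in slot $j$ from the new site and the live sites of the lower slots, and empty those slots. This chain has at most $2^j$ sites.

To delete a site, mark it as deleted and no longer live, and increment the counter of every list that contains it, in every group. When the counter of a list of $\LL_i$ reaches $k_{i+1}$, the live sites on this list are {\em evicted}: they cease to be live in that group. Once all counters have been processed, the evicted sites are inserted again. Hence every site in the current set is live in exactly one group.

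We restart from an empty structure, inserting all current sites, whenever the number of updates since the last restart exceeds half the size that the set had then.

\paragraph{Query.}
For each group, find the nearest site of its set $A_L$ at the query vertex. Return the best of these sites that has not been deleted.

\begin{lemma}
Let $s$ be the nearest site of the current set at $v$. In the group in which $s$ is live, $s$ is the nearest site of $A_L$ at $v$.
\end{lemma}
\begin{proof}
Let $i$ be the largest index with $s\in\Top_{k_i}(A_i,v)$. It exists because $k_0\ge|A|$. If $i=L$ we are done, since $k_L=1$. Otherwise at least $k_{i+1}$ sites of $A_{i+1}$ beat $s$ at $v$. Together with $s$ they belong to $\Top_{k_i}(A_i,v)\cap A_{i+1}$, and hence to one list of $\LL_i$. They have all been deleted, because $s$ is nearest among the current sites. So the counter of this list has reached $k_{i+1}$ and $s$ has been evicted, a contradiction.
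\end{proof}

\paragraph{Analysis.}
A list of $\LL_i$ evicts $\Ot(k_i)$ sites, at most once, and only after $k_i/2$ increments. A deletion causes $\Ot(1)$ increments per group, and reinsertions cause none. It follows that $O(\log n)$ slots are used, that there are $O(\log^2n)$ groups, and that an update causes $\Ot(1)$ amortized insertions. A chain is built in slot $j$ at most once per $2^j$ insertions, at cost $\Ot(2^j)$. So updates take $\Ot(1)$ amortized time, queries take $\Ot(1)$ time, and the restarts keep the space at $\Ot(|S|)$.

The correct answer to a query does not depend on our random choices. An adversary therefore learns nothing about them before the first error, and adaptivity does not help it. This proves Theorem~\ref{thm:main}.

\section{Voronoi Diagrams with Arbitrary Sites}\label{sec:voronoi}

In this section we prove Theorem~\ref{thm:static}. We first show how to break the dual of a spanning tree into simple parts. We then apply this to a spanning tree made of Voronoi cells.

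\subsection{Windows and kites}

A {\em window} is a triple $(y,U,W)$. Here $U$ is a subtree of $T_y$ containing $y$, given by a membership test, and $W$ is an interval of the tour of $U$, given by its first and last darts. We order $W$ from first to last. A dart $\alpha\in W$ that is not in $U$ is {\em paired} if $\bar\alpha\in W$, and {\em unpaired} otherwise. A {\em guide} to a hidden dart $\delta\in W$ is a procedure that answers two kinds of questions:
\begin{itemize}
\item for a paired $\alpha$ with $\alpha<\bar\alpha$, whether $\alpha<\delta\le\bar\alpha$;
\item for an unpaired $\alpha$, whether $\delta\le\alpha$.
\end{itemize}
A guide cannot compare $\delta$ with a paired dart, so binary search over $W$ is not available. To {\em search} the window is to output a list of $\Ot(1)$ darts that includes $\delta$, in $\Ot(1)$ time and with $\Ot(1)$ calls to the guide and the membership test. For every vertex $y$, fix a face $\phi_y$ incident to it.

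\begin{lemma}\label{lem:search}
After $n^{1+o(1)}$-time preprocessing, we can search every window $(y,U,W)$ in which no dart of $W$ has its tail on $\phi_y$.
\end{lemma}

The proof is in Section~\ref{sec:search}. Now let $\T$ be any spanning tree, and let a non-empty set of faces be {\em marked}. A {\em region} is a component of $\T^*$ after the marked faces are removed. Its {\em attachments} are the edges of $\T^*$ that join it to marked faces. Its {\em sides} are the maximal intervals of the tour of $\T$ that consist of darts of its faces.

Suppose that a side comes right after the dart $\alpha$ and ends with the dart $\beta$. By (T1), $\alpha$ and $\beta$ are darts of attachments, and the next side of the region comes right after $\bar\beta$. So a region has as many sides as attachments. A region with at most two attachments is a {\em kite}. We say that a side $W$ {\em is a window} if $(y,U,W)$ is a window for some known $y$ and $U\subseteq\T$.

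\begin{lemma}\label{lem:split}
Suppose that in $\Ot(1)$ time we can test whether an edge is in $\T$ and find the cyclic order of three darts in its tour. Let $t$ faces be marked, and consider a collection of regions whose sides are windows. We can break these regions into kites by marking $O(t)$ more faces. This takes $O(t)$ searches in sub-intervals of their sides and $\Ot(t)$ further time.
\end{lemma}
\begin{proof}
Keep the darts of marked faces in a balanced search tree, in tour order. The sides are the non-empty gaps between them, and we can step from a side to the next side of its region.

Take a region with at least three attachments. Let $W$ be one of its sides, coming after $\alpha$ and ending with $\beta$, and let $\gamma$ be a dart of a third attachment. Let $\pi$ be the path in $\T^*$ from the edge of $\alpha$ to the edge of $\beta$. Let $\psi$ be the face at which the path to the edge of $\gamma$ branches off $\pi$. The interval $W$ follows $\pi$, with excursions into subtrees that contain no attachment. Its unpaired darts cross the edges of $\pi$, and its paired darts cross the edges of the excursions.

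Let $\delta$ be the unpaired dart by which $W$ leaves $\psi$. We can implement a guide to $\delta$. For a paired dart the answer is always no, since $\psi$ is not in an excursion. For an unpaired dart $\lambda$, (T1) shows that $\delta\le\lambda$ if and only if $\gamma\notin(\lambda,\bar\lambda]$. So we search the window, and recognize $\delta$ as the first unpaired dart of $W$ in the output that passes this test. We then mark $\psi=\face(\delta)$.

Each of the three branches at $\psi$ contains an attachment of the old region. Hence the sum of $\max\{0,\text{number of attachments}-2\}$ over all regions drops by one. Initially this sum is at most $3t$.
\end{proof}

\subsection{Building the diagram}

Assume for now that we can find the owner of any vertex in $\Ot(1)$ time. Section~\ref{sec:location} explains where this ability comes from. We first record the owner of $p(s)$ for every $s\in S$. The cell of $s$ is non-empty exactly when this owner is $s$.

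\paragraph{Linking the cells.}
Fix a vertex $v_0$, and let $s_0$ be its owner. For every other site $a$ with a non-empty cell, use Lemma~\ref{lem:paths}(i) to find the dart $uw$ by which the shortest path from $p(a)$ to $v_0$ leaves $\Vor(a)$. Call this edge a {\em link}. The owner $b$ of $w$ beats $a$ at $w$, and hence at $v_0$ by Lemma~\ref{lem:beat}. So the pointers $a\mapsto b$ have no cycle and lead to $s_0$. The cells and the links therefore form a spanning tree $\T$ of $G$.

The darts of the links cut the tours of the cells into $O(|S|)$ intervals, and the tour of $\T$ is a concatenation of these intervals. We find their order by sorting the link darts within each cell with Lemma~\ref{lem:paths}(ii) and following the links. To locate any dart in the tour of $\T$, find the owner of its tail and do a binary search in that cell. An edge is in $\T$ if it is a link, or if both its endpoints have the same owner $a$ and it is in $T_{p(a)}$. So $\T$ meets the requirements of Lemma~\ref{lem:split}.

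\paragraph{Finding the kites.}
Mark the two faces of every link. For every site $a$ with a non-empty cell, also mark all faces that share a vertex with $\phi_{p(a)}$. These are $O(|S|)$ faces.

The tour of $\T$ and the tours of the cells have the same successor rule, except at link darts. A link dart and both of its successors belong to marked faces. Hence every side $W$ lies in one cell $\Vor(a)$, and is a maximal run of darts of unmarked faces in the tour of that cell. Thus $(p(a),\Vor(a),W)$ is a window, and Lemma~\ref{lem:search} applies to it and to its sub-intervals.

Lemma~\ref{lem:split} now breaks all regions into kites in $\Ot(|S|)$ time. The marked faces and the kites form the {\em diagram} of $S$. It is a version of the Voronoi diagram of~\cite{MPi} with $O(|S|)$ extra vertices. The {\em sites of a kite} are the at most two sites whose cells contain its sides. Every vertex of a face of a kite is the tail of a dart in one of its sides, so it is owned by one of these sites.

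\subsection{Point location}\label{sec:location}

For each cell, we store the darts of marked faces that have their tails in the cell, in tour order. With each such dart $\gamma$ we store at most three {\em candidates}: the owner of the head of $\gamma$, and the sites of the kite whose side follows $\gamma$, if there is one.

\begin{lemma}\label{lem:step}
Given the diagram of $S$, a site $a\in S$ and a vertex $v$, we can in $\Ot(1)$ time either find a site that beats $a$ at $v$ or conclude that $a$ owns $v$.
\end{lemma}
\begin{proof}
If $\Vor(a)$ is empty, the recorded owner of $p(a)$ beats $a$ at $v$ by Lemma~\ref{lem:beat}. Otherwise take any dart $\beta$ with tail $v$. By binary search, find the stored dart $\gamma$ of $\Vor(a)$ that equals $\beta$ or most closely precedes it in the tour of $T_{p(a)}$. Compare the candidates of $\gamma$ with $a$ at $v$.

Suppose that $a$ does not own $v$, and let the shortest path from $p(a)$ to $v$ leave $\Vor(a)$ by the dart $\alpha=uw$. By (T2), $\beta$ is in the block that follows $\alpha$. So $\alpha$ is either $\gamma$ or a dart of the side that follows $\gamma$. In both cases the owner of $w$ is a candidate. It beats $a$ at $w$, and hence at $v$.
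\end{proof}

To use this step we need a good starting site, which we take from a random sample as in the Delaunay hierarchy~\cite{Devillers}.

\begin{proof}[Proof of Theorem~\ref{thm:static}(a)]
A single site needs no structure. Otherwise split $S$ at random into halves $S_1$ and $S_2$, and build the structure recursively for both. The owner of a vertex in $S$ is the better of its owners in $S_1$ and $S_2$. This provides the ability assumed above, so we can build the diagram of $S$.

To answer a query at $v$, we recursively find the owner of $v$ in $S_1$ only. We then apply Lemma~\ref{lem:step} until it reports the owner in $S$. With high probability, for every $v$ only $O(\log n)$ sites of $S$ beat all of $S_1$ at $v$. Hence a query takes $O(\log n)$ steps on each of $O(\log n)$ levels. Each level of the construction takes $\Ot(|S|)$ time.
\end{proof}

The same structure reports all $j$ sites that beat a given site at $v$ in $\Ot(1+j)$ time. Descend through the halves, and stop at every subset whose nearest site does not qualify.

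\subsection{Covers}

We obtain covers from conflict lists of random samples, following Clarkson and Shor~\cite{CS}. Let $R\subseteq S$ be non-empty, and build the diagram of $R$. Below, cells and kites refer to $R$. Let $\Conf(v)$ be the set of sites of $S$ that beat every site of $R$ at $v$.

A vertex is {\em interior} to a kite $K$ if all its faces are in $K$. It is on the {\em border} of $K$ if some but not all of them are. Let $I_K$ be the set of sites $s$ such that $p(s)$ is interior to $K$ and $s\in\Conf(p(s))$. Let $L_K$ be the union of $I_K$ and the sets $\Conf(z)$, where $z$ ranges over the at most four endpoints of the attachments of $K$.

\begin{lemma}\label{lem:kite}
If $v$ is incident to a face of $K$, then $\Conf(v)\subseteq L_K$. Moreover, the set of faces of $K$ is determined by its sites and the darts of its attachments, without further reference to $R$.
\end{lemma}
\begin{proof}
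The edges with exactly one face in $K$ form a subgraph with even degrees, whose non-tree edges are the attachments. Such a subgraph is determined by its non-tree edges. So it is the sum modulo $2$ of the attachments and, for each side, the tree path between the first and last tails of that side. For a side in $\Vor(a)$ this is a path of $T_{p(a)}$ between two endpoints of attachments. The boundary of $K$ and one dart of a face of $K$ determine $K$, which gives the second claim. It also follows that every border vertex is an ancestor, in its cell, of an endpoint of an attachment.

Let $s\in\Conf(v)$, and consider the shortest path from $p(s)$ to $v$. By Lemma~\ref{lem:beat}, $s\in\Conf(x)$ for every vertex $x$ on this path. If the path contains a border vertex $x$, let $a$ be its owner, and let $z\in\Vor(a)$ be an endpoint of an attachment that descends from $x$. Then $s$ beats $a$ at $x$ and hence at $z$, so $s\in\Conf(z)$. If the path contains no border vertex, all its vertices are interior, and $s\in I_K$.
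\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}(b)]
If $|S|\le4k$, output the single list $S$. Otherwise repeat the following $\Theta(\log n)$ times. Put each site in $R$ independently with probability $1/(2k)$. If $R\neq\emptyset$, output $L_K$ for every kite $K$, and $\Conf(z)$ for every vertex $z$ of a marked face.

Fix a vertex $v$. With probability at least $1/4$, $R$ is non-empty and disjoint from $\Top_k(S,v)$. Then $\Top_k(S,v)\subseteq\Conf(v)$, which is contained in a list by Lemma~\ref{lem:kite}. So with high probability the lists form a $k$-cover.

With high probability, $R$ meets every member of size at least $ck\log n$ in any fixed family of polynomially many subsets of $S$, for a suitable constant $c$. Applied to the sets $\Top_j(S,z)$, this gives $|\Conf(z)|=O(k\log n)$ for all $z$. For $I_K$, note that it consists of the sites $s$ such that $p(s)$ is interior to $K$ and $s$ beats the sites of $K$ at $p(s)$. By Lemma~\ref{lem:kite}, this is one of polynomially many sets defined independently of $R$. It is disjoint from $R$, so $|I_K|=O(k\log n)$. There are $O(|R|)=O(|S|/k+\log n)$ lists per repetition, so their total size is $\Ot(|S|)$.

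We compute the sets $\Conf(z)$ by reporting queries in the structure for $S$. For the sets $I_K$, take every site $s\in\Conf(p(s))$, locate one dart with tail $p(s)$ in the tour of $\T$, and add $s$ to the list of the kite containing that dart, if any. By Lemma~\ref{lem:kite} this adds only members of $L_K$. The total time is $\Ot(|S|)$.
\end{proof}

\section{Applications}\label{sec:apps}

All results in this section hold with high probability. Reversing the arcs gives Theorem~\ref{thm:main} for distances from the query vertex to the sites. Keeping one set of sites per label gives the following.

\begin{corollary}
A directed planar graph with labeled vertices can be preprocessed in $n^{1+o(1)}$ time and space so that changing a label takes $\Ot(1)$ amortized time, and the exact distance from a given vertex to the nearest vertex with a given label is found in $\Ot(1)$ time.
\end{corollary}

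\paragraph{Closest pairs.}
Consider red and blue sites, and let the cost of a red site $a$ and a blue site $b$ be $\omega(a)+d(p(a),p(b))+\omega(b)$. Eppstein~\cite{Eppstein} proved the following for an arbitrary cost function on $N$ red and blue elements. If each color supports insertions, deletions, and finding the cheapest partner of a given element of the other color in time $T$, then a cheapest pair can be maintained in $O(T\log^2N)$ amortized time per update. Theorem~\ref{thm:main}, applied to $G$ and to its reverse, gives $T=\Ot(1)$.

\begin{corollary}\label{cor:pair}
After $n^{1+o(1)}$-time preprocessing, a cheapest red-blue pair can be maintained in $\Ot(1)$ amortized time per insertion or deletion of a site.
\end{corollary}

For example, the stable assignment of vertices to centers with quotas studied in~\cite{EGKM} is obtained by repeatedly matching the closest pair. It can now be computed in $n^{1+o(1)}$ time instead of $\Ot(n^{1.5})$.

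\paragraph{Additional arcs.}
Suppose that a distance query comes with $k$ new arcs, which need not preserve planarity. Querying all pairs of their endpoints takes $\Ot(k^2)$ time, and the technique of Fakcharoenphol and Rao~\cite{FR} takes $\Ot(\sqrt{nk})$ time. The following bound is optimal up to logarithmic factors.

\begin{corollary}\label{cor:arcs}
After $n^{1+o(1)}$-time preprocessing, given vertices $u,v$ and $k\ge1$ additional arcs of non-negative length, the $u$-to-$v$ distance in the augmented graph can be found in $\Ot(k)$ time.
\end{corollary}
\begin{proof}
Start with a red site at $u$ and a blue site at $v$, both of weight $0$. For each new arc, add a blue site at its tail, weighted by its length. Repeatedly take a cheapest pair, say of cost $\lambda$. If its blue site represents $v$, return $\lambda$. Otherwise delete the blue site, and insert a red site of weight $\lambda$ at the head of the corresponding arc. This is Dijkstra's algorithm on the graph whose nodes are $u$, $v$ and the new arcs. It makes $O(k)$ updates to the structure of Corollary~\ref{cor:pair}.
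\end{proof}

Rebuilding after every $\sqrt n$ insertions gives an exact distance oracle with $n^{1/2+o(1)}$ amortized time per operation, under arbitrary arc insertions that keep the graph planar. If the operations are known in advance, deletions can be allowed too: at each rebuild, leave out the arcs that will be updated before the next one, and pass those currently present to Corollary~\ref{cor:arcs}. Das, Probst Gutenberg and Wulff-Nilsen~\cite{DGW} obtained $\Ot(\sqrt n)$ time in these two settings for changes of lengths in a fixed graph.

\section{Searching a Window}\label{sec:search}

It remains to prove Lemma~\ref{lem:search}. We do not use Theorem~\ref{thm:static} here, and we use Lemma~\ref{lem:split} only for windows that we have already shown how to search.

\paragraph{Pieces and zones.}
The {\em boundary} $\partial Z$ of a set $Z$ of faces consists of the vertices incident to faces both inside and outside $Z$. Let $m=\lceil\log_2\log_2n\rceil$ and $r_i=n^{i/m}$. We use a recursive division of the faces into {\em pieces} on levels $0,\dots,m$. The pieces on level $0$ are the single faces, and the only piece on level $m$ contains all faces. There are $O(n/r_i)$ pieces on level $i$, and the boundaries of the children of any one of them have total size $O(r_i/\sqrt{r_{i-1}})$. Such a division can be computed in near-linear time~\cite{KMS}; see~\cite[Section~5]{GMWW} for the bound within one piece.

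Let $\out(P)$ be the set of faces outside the piece $P$. The {\em parts} of $P$ are its children and $\out(P)$, if the latter is non-empty. They partition the faces. Let $B(P)$ be the union of their boundaries. Then
\begin{equation}\label{eq:size}
\sum_P|B(P)|^2=\sum_{i=1}^m O\!\left(\frac n{r_i}\cdot\frac{r_i^2}{r_{i-1}}\right)=O(m\,n^{1+1/m})=n^{1+o(1)}.
\end{equation}
A {\em zone} is either a piece $P$ on one of the levels $1,\dots,m-1$, or a set $\out(Q)$ for a child $Q$ of a piece $P$. In both cases the zone $Z$ is a union of parts of $P$. We put $B(Z)=B(P)$, so $\partial Z\subseteq B(Z)$. The {\em subzones} of $Z$ are the parts of $P$ contained in $Z$, other than single faces. A sequence of successive subzones goes up through complements of pieces and then down through pieces. So it has length at most $2m$.

A window $(y,U,W)$ {\em fits} the zone $Z$ if $y\in\partial Z$ and every dart of $W$ has its face in $Z$ and its tail outside $\partial Z$. The windows of Lemma~\ref{lem:search} fit $\out(\phi_y)$. We show how to search every window that fits a zone.

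\begin{lemma}\label{lem:sides}
Let $y\in\partial Z$, and suppose that all faces incident to $B(Z)$ are marked. Let $W'$ be a side of a region of $T_y^*$ that meets $Z$. Let $y'$ be the lowest ancestor in $B(Z)$ of its first tail, and let $U'$ be the subtree of $T_y$ rooted at $y'$. Then $(y',U',W')$ is a window that fits a subzone of $Z$.
\end{lemma}
\begin{proof}
All faces at a vertex outside $B(Z)$ lie in one part. Hence each region lies in one part, and ours lies in a part $Z'\subseteq Z$. It is not a single face, because those are marked.

No tail in $W'$ is in $B(Z)$, and consecutive tails are equal or adjacent in $T_y$. So they lie in one component $C$ of $T_y-B(Z)$. As $y\in B(Z)$, the root of $C$ has a parent, and this is $y'$. All faces incident to $C$ are in $Z'$. One of them is incident to $y'\in B(Z)$, so $y'\in\partial Z'$.

By uniqueness of shortest paths, $U'$ is a subtree of $T_{y'}$. Membership in $U'$ is an ancestor test. The tours of $U'$ and $T_y$ have the same successor rule at proper descendants of $y'$, so $W'$ is an interval of the tour of $U'$.
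\end{proof}

\paragraph{Preprocessing.}
For every zone $Z$ and every $y\in\partial Z$ we build a structure $D(y,Z)$. We handle each zone after its subzones: first the pieces by increasing level, then their complements by decreasing level.

Mark the $O(|B(Z)|)$ faces incident to $B(Z)$, and sort their darts in the tour of $T_y$. One pass over this list, with a stack of ancestors, finds the vertex $y'$ of Lemma~\ref{lem:sides} for every side. The sides in $Z$ and their sub-intervals fit subzones, so we can already search them. Apply Lemma~\ref{lem:split} to $T_y$ and the regions in $Z$.

Take the subgraph of $T_y^*$ induced by the faces of $Z$, and contract each kite to one node. The result is a forest with $O(|B(Z)|)$ nodes and maximum degree $3$. We store a centroid decomposition of each of its trees, which repeatedly removes an edge that splits the tree in a balanced way and has depth $O(\log n)$. We also store the sides of the kites with their vertices $y'$ and subzones, and the darts with tail in $\partial Z$ in tour order.

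\paragraph{Translating questions.}
The guide knows about $U$, whereas $D(y,Z)$ describes $T_y$. The next lemma bridges the two. We regard the tour of $T_y$ as a linear order that starts at the first dart of $W$.

\begin{lemma}\label{lem:translate}
Let $(y,U,W)$ fit $Z$, and let a guide to $\delta\in W$ be given. Each of the following can be decided with at most two calls to the guide, $\Ot(1)$ membership tests and $\Ot(1)$ further time:
\begin{enumerate}
\item[(i)] for a dart $\beta$ with tail in $\partial Z$, whether $\delta\le\beta$;
\item[(ii)] for a dart $\beta$ not in $T_y$, whether $\delta$ lies in the cyclic interval $(\beta,\bar\beta]$ of the tour of $T_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first compare $\delta$ with an arbitrary dart $\beta\notin W$. If $\beta$ comes after the last dart of $W$, then $\delta\le\beta$. Otherwise, by (T2), $\beta$ lies in the block that follows some dart $\alpha\in W$. This is the dart by which the shortest path from $y$ to the tail of $\beta$ leaves $U$, and Lemma~\ref{lem:paths}(i) finds it. Its head is outside $U$, so it is unpaired. The block does not contain $\delta$, so $\delta\le\beta$ if and only if $\delta\le\alpha$, which the guide decides.

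This proves (i), since no dart of $W$ has its tail in $\partial Z$. In (ii), neither $\beta$ nor $\bar\beta$ is in $U$. If both are in $W$, they are paired and the guide gives the answer. Otherwise each of them is unpaired or outside $W$. We compare $\delta$ with both, and these two comparisons determine the answer.
\end{proof}

\paragraph{The search.}
Let $(y,U,W)$ fit $Z$. The search has three steps.
\begin{enumerate}
\item By binary search with Lemma~\ref{lem:translate}(i), find the dart $\beta$ with tail in $\partial Z$ that most closely precedes $\delta$ in the cyclic tour of $T_y$. Select the stored tree that contains $\face(\beta)$.
\item Follow the centroid decomposition of this tree. By (T1), Lemma~\ref{lem:translate}(ii) tells on which side of each edge $\face(\delta)$ lies. We end at a marked face or at a kite.
\item At a marked face, output its three darts. At a kite, recursively search each of its at most two sides $(y',U',W')$, and output both lists. To answer a question about a dart $\alpha\in W'$, apply Lemma~\ref{lem:translate}(ii) to $\alpha$. For a paired dart, return the result. For an unpaired dart, answer that $\delta\le\alpha$ exactly when $\delta\notin(\alpha,\bar\alpha]$.
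\end{enumerate}

We check that $\delta$ is output. In step~1, the darts in $(\beta,\delta]$ have tails outside $\partial Z$. So the successor of $\beta$ has a different tail, which means that $\beta$ is in $T_y$ and its successor belongs to $\face(\beta)$. From there to $\delta$, the tour changes faces only across edges of $T_y^*$ with an endpoint outside $\partial Z$. Such an edge has both its faces in $Z$ or neither. Hence $\face(\beta)$ and $\face(\delta)$ are in the same stored tree, and step~2 finds the node containing $\face(\delta)$.

If this node is a kite, one of its sides $W'$ contains $\delta$. The darts of $W'$ that are not in $U'$ are exactly its darts that are not in $T_y$, so Lemma~\ref{lem:translate}(ii) applies to them. If such a dart $\alpha$ is unpaired, then $(\alpha,\bar\alpha]$ meets $W'$ in precisely the darts after $\alpha$. So step~3 supplies a correct guide for this side, and by induction that call outputs $\delta$.

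The call for the other side receives meaningless answers. This is harmless, because the running time of a call does not depend on the answers being consistent. If step~1 of such a call finds no stored tree, the call outputs nothing.

\paragraph{Analysis.}
The recursion has depth at most $2m$. At depth $j$ there are at most $2^j$ calls, and each asks its guide $O(\log n)$ questions. A question at depth $j$ turns into at most two questions at depth $j-1$ and $\Ot(1)$ other work. So it costs $\Ot(2^j)$ time and at most $2^j$ calls to the original guide. The whole search therefore costs $\Ot(4^{2m})=\Ot(1)$, and outputs $O(2^{2m})=\Ot(1)$ darts.

Consequently $D(y,Z)$ is built in $\Ot(|B(Z)|)$ time. Since degrees are bounded, each $y\in B(P)$ lies on the boundary of $O(1)$ of the zones defined from $P$. By~\eqref{eq:size}, the preprocessing takes $n^{1+o(1)}$ time and space. This proves Lemma~\ref{lem:search}, and with it Theorems~\ref{thm:static} and~\ref{thm:main}.

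\appendix
\section{Deferred Proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
We let the oracle carry a sketch of the path in the low-order digits of its answer. The sketch is the usual one for recovering an element of a set by sampling at geometric rates, as in~\cite{AGM}.

Number the darts $1,\dots,N$. Given labels $\lambda(\alpha)\in\{0,\dots,2N^3\}$, multiply the perturbed integer lengths by $N^5$ and add the labels. Shortest paths do not change, and a distance modulo $N^5$ is the sum of the labels along the path. We build the oracle of Theorem~\ref{thm:oracle} for $O(\log^2n)$ labelings. One has $\lambda\equiv1$ and reports the number of darts on a shortest path. In addition, for each $j=0,\dots,\lceil\log_2N\rceil$ we take $\Theta(\log n)$ independent random labelings. In each of them, dart number $i$ is sampled with probability $2^{-j}$. It gets the label $N^3+i$ if it is sampled, and $0$ otherwise. The sum of the labels reveals how many darts of the path were sampled, and identifies the dart if there is exactly one.

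Consider a shortest path with $h\ge1$ darts, and take $j$ with $h\le2^j<2h$. Call a dart of the path {\em central} if at most $3h/4$ darts lie on either side of it. At least $h/2$ darts are central. So with probability at least
\[
\frac h2\cdot2^{-j}\,(1-2^{-j})^{h-1}\ge\frac1{4e},
\]
exactly one dart of the path is sampled and it is central. With high probability this happens in some labeling for every pair of endpoints. Centrality can be checked with the labeling $\lambda\equiv1$, so we can find a central dart of any shortest path in $\Ot(1)$ time. Subpaths of shortest paths are shortest paths, and (i) follows by binary search.

For (ii), cut the tour of $T_y$ just before a fixed dart with tail $y$. It suffices to compare two distinct darts $\beta$ and $\beta'$ in the resulting linear order. Apply (i), with an ancestor test as the predicate, to find the lowest common ancestor $z$ of their tails. In the same way find the edge from $z$ to its parent and the first dart on the path from $z$ to each tail. If a tail is $z$ itself, use the dart $\beta$ or $\beta'$ in that role. If the two darts at $z$ coincide, the one of $\beta,\beta'$ with tail $z$ comes first. Otherwise the order is the clockwise order of the two darts around $z$, starting after the dart to the parent of $z$, or at the fixed dart if $z=y$.
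\end{proof}

\end{document}
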